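\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\je}{\langle\eta\rangle}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\ub}{\bar u}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\gm}{\nabla_{\!\mu}}
\newcommand{\Dm}{\Delta_\mu}
\newcommand{\dv}{\operatorname{div}_\mu}

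\title{Global Steady Prandtl Expansion Over a Moving Boundary:\\ Reversed Flow and Fluid at Rest}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every self-similar boundary layer on a uniformly moving wall is the inviscid limit of exact steady Navier-Stokes flows on the whole quadrant $(1,\infty)\times(0,\infty)$, with an expansion to arbitrary order. Neither the size nor the sign of the wall speed is restricted. This includes a wall moving against the stream, where the layer has an infinitely long region of reversed flow, and a wall moving through fluid at rest. When the outer speed is positive, all Prandtl layers near a self-similar one are covered as well. The range of wall speeds is optimal among uniformly monotone layers of thickness $\sqrt x$. The proof combines a multiplier that cancels the convective terms across the line of zero velocity, a spectral gap common to all profiles, and a compactness argument.
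\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Omega=(1,\infty)\times(0,\infty)$. We study the steady Navier-Stokes system
\begin{equation}\label{NS}
\begin{aligned}
&U^{NS}U^{NS}_X+V^{NS}U^{NS}_Y+P^{NS}_X=\eps\Delta U^{NS},\\
&U^{NS}V^{NS}_X+V^{NS}V^{NS}_Y+P^{NS}_Y=\eps\Delta V^{NS},\qquad U^{NS}_X+V^{NS}_Y=0
\end{aligned}
\end{equation}
in $\Omega$, with wall speed $u_b\ne0$ and outer Euler flow $(\lambda,0)$, $\lambda\ge0$:
\begin{equation}\label{BC}
[U^{NS},V^{NS}]\big|_{Y=0}=[u_b,0],\qquad \lim_{Y\to\infty}[U^{NS},V^{NS}]=[\lambda,0].
\end{equation}

Iyer \cite{Iy} justified Prandtl's expansion on all of $\Omega$ for $\lambda=1$ and $u_b=1-\delta$ with $\delta$ small. In that regime the tangential velocity stays close to $1$. Boundary layer theory predicts a global layer in two further regimes, in which this velocity has no positive lower bound. It changes sign inside the layer when $u_b<0$, and it vanishes at the edge of the layer when $\lambda=0$.

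\textit{We construct Navier-Stokes flows obeying the Prandtl expansion on all of $\Omega$ for every pair $(\lambda,u_b)$, $u_b\neq0$, that admits a self-similar layer.}

\subsection*{Boundary Layer Expansion}

Put $x=X$ and $y=Y/\sqrt\eps$, and write the Prandtl stream function as $\sqrt{2x}\,F(\frac12\log x,\,y/\sqrt{2x})$. Prandtl's equation becomes the following problem for $F(t,\eta)$:
\begin{equation}\label{Pr}
F_{\eta\eta\eta}+(F+F_t)F_{\eta\eta}-F_\eta F_{\eta t}=0,\qquad [F,F_\eta]\big|_{\eta=0}=[0,u_b],\qquad F_\eta\big|_{\eta=\infty}=\lambda .
\end{equation}
A \emph{Prandtl layer} is a smooth solution of \eqref{Pr} on $t\ge0$, $\eta\ge0$. It is self-similar if it does not depend on $t$.

\begin{definition}
A \emph{profile} is a solution on $[0,\infty)$ of
\begin{equation}\label{Bl}
f'''+ff''=0,\qquad f(0)=0,\qquad f'(0)\ne0,\qquad f'(\infty)=\lambda\ge0 .
\end{equation}
\end{definition}

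There are three types of profile.
\begin{itemize}
\item[(F)] \emph{Forward}: $\lambda>0$, $f'(0)>0$. The uniform flow $f=\lambda\eta$ is one of them.
\item[(R)] \emph{Reversed}: $\lambda>0>f'(0)$. These exist when $|f'(0)|/\lambda$ does not exceed a critical value, computed to be $0.3541$, and they are in general not unique \cite{KA,HL,HLN}. Our proof does not use these facts and applies to all branches.
\item[(S)] \emph{Sakiadis}: $\lambda=0$ \cite{Sa,BBT}. Then $f'>0$ and $f(\infty)$ is finite.
\end{itemize}
We set $\kappa=f(\infty)$ in case (S), and $\kappa=0$ otherwise.

Following Kaplun \cite{Ka}, we write the expansion in parabolic coordinates:
\begin{equation}\label{coord}
h=\sqrt{\eps/2},\qquad \xi+ih\eta=\sqrt{X+iY},\qquad t=\log\xi,\qquad \mu=he^{-t},\qquad z=\mu\eta .
\end{equation}
Then $\Omega\subset\cD:=\{t>0,\ 0<z<1\}$, and $\xi^2\simeq X+Y$ on $\Omega$. With $[U^{NS},V^{NS}]=[\Psi^{NS}_Y,-\Psi^{NS}_X]$, the expansion is
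\begin{equation}\label{exp}
\Psi^{NS}=\lambda Y+\sqrt{2\eps}\,\xi\sum_{j=0}^{n+1}h^j\big(G_j(t,\eta)+E_j(t,z)\big)+\Psi^{\rm rem}.
\end{equation}
The $G_j$ are boundary layer terms. The $E_j$ are Euler terms: $\xi E_j$ is harmonic in $(X,Y)$. At leading order,
\begin{equation}\label{lead}
G_0=F-\lambda\eta-d_0(t),\qquad E_0(t,0)=d_0(t):=\lim_{\eta\to\infty}(F-\lambda\eta).
\end{equation}

\subsection*{Boundary Data:}

The datum of the problem is the Prandtl layer $F$, whose trace at $t=0$ is the leading order in-flow. Let
\[
|g|_k:=\max_{i+j\le k}\ \sup_{t,\eta\ge0}\ \je^ke^{\kappa\eta/2}|\p_t^i\p_\eta^jg| .
\]
Given a profile $f$, we assume that
\begin{equation}\label{H}
\text{either }F=f\ \ (\text{and }\delta:=0),\quad\text{or }\lambda>0\text{ and }\ |F_\eta-f'|_M+|e^{\sigma t}F_{\eta t}|_M\le\delta .
\end{equation}
Here $\delta$ measures the distance from $F$ to $f$. It places no restriction on the mismatch $\lambda-f'(0)$.

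\subsection*{Main Result:}

\begin{theorem}\label{main}
Let $f$ be any profile, $n\ge1$ and $0<\sigma<1$. There are $M,\delta_0,\eps_0,C>0$, depending only on $f,n,\sigma$, with the following property. Let $F$ be a Prandtl layer satisfying \eqref{H} with $\delta\le\delta_0$. Then there are terms $G_j,E_j$ as above, independent of $\eps$, with
\begin{equation}\label{GE}
|G_0|_6+\|E_0\|_{C^2}+\sum_{j\ge1}\big(|e^tG_j|_6+\|e^tE_j\|_{C^2}\big)\le C,
\end{equation}
such that for every $\eps\le\eps_0$ the problem \eqref{NS} - \eqref{BC} has a smooth solution of the form \eqref{exp} with
\begin{equation}\label{rem}
|\nabla\Psi^{\rm rem}|\le C\,\eps^{\frac n2+\frac14}\,(X+Y)^{-\frac12}\qquad\text{on }\Omega .
\end{equation}
If $F=f$, then $E_0$ is constant and $G_1=E_1=0$.
\end{theorem}

In the notation of \cite{Iy}, let $[u^0_p,v^0_p]=[\p_y,-\p_x]\big(\sqrt{2x}\,G_0(\frac12\log x,y/\sqrt{2x})\big)$ and $v^1_e=-\p_X(\sqrt2\,\xi E_0)$.

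\begin{corollary}[Inviscid $L^\infty$ Convergence]\label{cor}
For $n\ge2$ the solutions of Theorem \ref{main} satisfy
\begin{align}
&\sup_\Omega\big|U^{NS}-\lambda-u^0_p(X,y)\big|\,X^{\frac12}\lesssim\sqrt\eps,\label{corU}\\
&\sup_\Omega\big|V^{NS}-\sqrt\eps\,v^0_p(X,y)-\sqrt\eps\,v^1_e(X,Y)\big|\,X^{\frac12}\lesssim\eps .\label{corV}
\end{align}
If $F=f$, then
\begin{equation}\label{corS}
\Big|U^{NS}-iV^{NS}-\frac{f'(\eta)+i\mu f(\eta)}{1+i\mu\eta}\Big|\lesssim\eps\,(X+Y)^{-\frac12}.
\end{equation}
\end{corollary}

In case (R) these flows have $U^{NS}<0$ in a region $0<Y<c\sqrt{\eps X}$ along the entire wall. In case (S), \eqref{corS} identifies the flow outside the layer as the entrainment flow $U-iV=i\kappa\sqrt{\eps/2}\,(X+iY)^{-1/2}$.

Beyond the critical upstream speed, there is no uniformly monotone layer of thickness $\sqrt x$ to justify, self-similar or not:

\begin{proposition}[Optimality of the Range]\label{opt}
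Let $\lambda>0>u_b$. Suppose there is a Prandtl layer with $|F_\eta-\lambda|_5<\infty$ and $\inf_{t\ge0}F_{\eta\eta}(t,\eta)>0$ for every $\eta\ge0$. Then there is a profile with $f'(0)=u_b$ and $f'(\infty)=\lambda$.
\end{proposition}

\begin{remark}[Comparison with \cite{Iy}]
By the estimates of \cite[Section 3]{Iy} and interpolation, the layers considered there satisfy \eqref{H} with $f=\eta$ and $\sigma=\frac14$ once the mismatch is small. Thus the single profile $f=\eta$ gives the existence and convergence statement of \cite{Iy}, with the weight $X^{1/4}$ for $U^{NS}$ improved to $X^{1/2}$.
\end{remark}

\begin{remark}[What is not proved]
In \cite{Iy} the in-flow values of the Euler correctors come from the construction, while those of the intermediate layers and of the remainder are prescribed, and the remainder is unique. Here only $F$ is prescribed. All corrections to the in-flow, which are $O(\sqrt\eps)$, come from the construction, and we make no uniqueness claim. In case (S) we treat only the self-similar layer. For $\lambda>0$, a layer that converges to $f$ at a rate $e^{-\sigma't}$, $\sigma'>\sigma$, in $|\cdot|_{M+1}$ but starts far from $f$ is covered only on $X>X_1$ for some large $X_1$, by rescaling.
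\end{remark}

\subsection*{Existing Literature:}

Guo and Nguyen \cite{GN} justified the steady expansion over a forward moving plate on a short interval, and Iyer \cite{Iy} reached $X=\infty$ for small mismatch. For a wall at rest, local results are due to Guo and Iyer \cite{GI}, G\'erard-Varet and Maekawa \cite{GM}, and Gao and Zhang \cite{GZ}. The global theorem near the Blasius layer is due to Iyer and Masmoudi \cite{IM}; it covers the value $u_b=0$, which we omit. A global expansion under strong suction is proved in \cite{MW3}. Jia and Tao \cite{JT} use a compactness argument in a periodic channel with counter-moving walls, where the limiting shear flow changes sign.

The classical theory of the Prandtl equation \cite{OS,Se} concerns positive solutions. With reversal the equation is forward-backward parabolic. Iyer and Masmoudi \cite{IMr} study it near reversed Falkner-Skan profiles, and Dalibard, Marbach and Rax \cite{DMR} develop a theory for problems of this type. These works do not address the inviscid limit. We have not found in the literature a validity result, even a local one, for the layers (R) or (S).

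\subsection*{Profiles and the Spectral Gap (Chapter I):}

In the coordinates \eqref{coord}, a profile solves the Navier-Stokes equations up to $O(\mu^2)$. We seek a remainder decaying like $e^{-Nt}$. Lemma \ref{gap} shows that the linearized Prandtl equation has no mode $e^{\gamma t}$ with $-2<\operatorname{Re}\gamma<-1$, for any profile. The proof uses the linearized Crocco unknown (compare \cite{OS,MW}). We take $N=\frac32$. This choice makes the conjugated Laplacian symmetric, and it gives exactly the decay needed for the nonlinearity.

\subsection*{The Linear Estimate (Chapter II):}

Let $\phi,\theta$ be the stream function and vorticity of the remainder, and $\ub$ the velocity of the layer. The large terms in the vorticity equation are $\ub\theta_t-\ub_{\eta\eta}\phi_t$. The multipliers of \cite{GN,GI,GZ,IM} divide by $\ub$, which we cannot do. We use $a\theta+b\phi$, in the spirit of Arnold's energy-Casimir functional \cite{Ar}. The large terms then cancel wherever
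\begin{equation}\label{abc}
c:=b\ub+a\ub_{\eta\eta}
\end{equation}
is constant. The viscous term has a good sign if $a\ge0$, and $a=0$, $b<0$ at the wall. In case (R) these requirements are compatible with $c=1$, because $\ub<0$ at the wall and $\ub_{\eta\eta}>0$ where $\ub=0$. In case (S) we take $c=0$ away from the wall and add a positivity estimate modelled on \cite{GN}. This leaves a lower order term, which we remove by compactness, using the spectral gap at low frequencies and Rayleigh's equation at high frequencies.

\subsection*{Existence (Chapter III):}

We continue the linear operator to all $t\in\R$ and solve there. This avoids having to impose in-flow conditions in a region where the fluid moves upstream. A contraction argument completes the proof.

\subsection*{Notation and Important Parameters}

Constants in $\lesssim$ and $O(\cdot)$ may depend on $f,n,\sigma$ and on the exponents $m,N$, but not on $h$ or $\delta$. The symbol $\|\cdot\|$ denotes the $L^2(dt\,d\eta)$ norm, and $\hat\eta=\eta/\je$. We set
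\[
\iota=0,\ \ m\ge3\quad\text{if }\lambda>0;\qquad\qquad \iota=1,\ \ m=1\quad\text{if }\lambda=0 .
\]

\part*{Chapter I: Construction of Profiles}
\addcontentsline{toc}{part}{Chapter I: Construction of Profiles}

\section{Overview of Results}

Write $\Psi^{NS}=\sqrt{2\eps}\,\xi\,\Psi(t,\eta)$. The change of variables \eqref{coord} is conformal. It gives
\begin{equation}\label{vel}
U^{NS}-iV^{NS}=\frac{\Psi_\eta+i\mu(\Psi+\Psi_t)}{1+iz},\qquad
\Delta\Psi^{NS}=\frac{W}{2h\xi},\qquad W:=\frac{\Psi_{\eta\eta}+\mu^2(\Psi_{tt}+\Psi_t)}{1+z^2},
\end{equation}
and the vorticity equation becomes
\begin{equation}\label{Nmu}
\cN_\mu(\Psi):=\p_t(\Psi_\eta W)-\p_\eta\big((\Psi+\Psi_t)W\big)-W_{\eta\eta}-\mu^2(\p_t-1)(\p_t-2)W=0 .
\end{equation}
The wall conditions are $\Psi=0$ and $\Psi_\eta=u_b$. Let $\cN_0$ be this operator with $\mu=z=0$. Differentiating \eqref{Pr} in $\eta$ gives $\cN_0(F)=0$. We denote by $\cL_F$ the linearization of $\cN_0$ at $F$.

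\begin{theorem}\label{approx}
Under the hypotheses of Theorem \ref{main}, there are $G_j,E_j$ as described there such that $\Psi^a=\lambda\eta+\sum_{j=0}^{n+1}h^j(G_j+E_j)$ satisfies the wall conditions and the following bounds. Let $W^a$ be given by \eqref{vel}, and put $\Xi=\Psi^a-F$ and $\Upsilon=W^a-F_{\eta\eta}$. Then on $\cD$, for $i\le1$ and $|\alpha|\le1$,
\begin{align}
|\cN_\mu(\Psi^a)|&\lesssim h^{n+1}e^{-2t}\je^{-8}e^{-\kappa\eta/2},\label{res}\\
\je^{-1}|\p_t^i\Xi|+|\p_t^i\Xi_\eta|+\je^8e^{\kappa\eta/2}|\p^\alpha\Upsilon|&\lesssim(\delta+h)\mu,\label{Xi1}\\
|\p_t^i\Xi|+\je|\p_t^i\Xi_\eta|&\lesssim h\mu\qquad\text{if }F=f.\label{Xi2}
\end{align}
\end{theorem}

\section{The Self-Similar Layers}

\begin{lemma}\label{prof}
If $\lambda>0$, then $f'-\lambda$ and all its derivatives have Gaussian decay. In case (F), $\inf f'>0$. In case (R), $f''>0$, $f'$ has a single zero $\eta_c$, and $f'''(\eta_c)>0$. In case (S), $f'>0$, $f'''>0$ on $(0,\infty)$, $0<\kappa<\infty$, and $f'=C_0e^{-\kappa\eta}(1+O(e^{-\kappa\eta}))$ with $C_0>0$; this expansion may be differentiated.
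\end{lemma}
\begin{proof}
Put $\Lambda=\exp\int_0^\eta f$. Then $f''=f''(0)/\Lambda$, so $f'$ is monotone. If $\lambda>0$, then $f\sim\lambda\eta$, which gives the decay. In case (R), $f<0$ on $(0,\eta_c]$, so $f'''=-ff''>0$ there.

Let $\lambda=0$. Then $f'$ has the sign of $f'(0)$. If this sign were negative, $f$ would be negative and $|f''|$ increasing, which is impossible. Hence $f$ increases and $f''<0$ decays exponentially. So $f$ converges exponentially to some $\kappa>0$, and inserting this into $f''=f''(0)/\Lambda$ gives the expansion.
\end{proof}

Equation \eqref{mode} below is $\cL_f(e^{\gamma t}g)=0$.

\begin{lemma}[Spectral Gap]\label{gap}
Let $1<N<2$, $\tau\in\R$ and $\gamma=i\tau-N$. Suppose that $g(0)=g'(0)=0$, that $g',\je^mg'',\hat\eta\je^mg'''\in L^2(0,\infty)$, and that
\begin{equation}\label{mode}
-g''''-fg'''+(\gamma-1)f'g''-f''g'-(\gamma+1)f'''g=0 .
\end{equation}
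Then $g=0$.
\end{lemma}
\begin{proof}
The function $g$ is smooth on $[0,\infty)$. By \eqref{mode}, $g'''+fg''-\gamma f'g'+(\gamma+1)f''g$ is constant. Each term lies in $L^2(1,\infty)$, so the constant is zero. For $r=g''+fg'$ this says $r'=(\gamma+1)(f'g'-f''g)$. Using $f'''=-ff''$, we find
\begin{equation}\label{req}
r''+fr'=(\gamma+1)f'r,\qquad r'(0)=0 .
\end{equation}

The hypotheses give $g''=O(\eta^{-m})$ and $g'=O(\eta^{\frac12-m})$. Hence $r'$ and $fr$ tend to zero at infinity. For large $\eta$ we have $f'>0$, and Kato's inequality gives
\[
(|r|'+f|r|)'\ge(2-N)f'|r|\ge0 .
\]
Therefore $|r|'+f|r|\le0$ for large $\eta$, and so $r=O(1/\Lambda)$. Then also $r'+fr=-(\gamma+2)\int_\eta^\infty f'r=O(1/\Lambda)$. These bounds justify the following integrations by parts.

Multiply \eqref{req} by $\Lambda\bar r$ and take real parts. This gives $\int\Lambda|r'|^2=(N-1)\int\Lambda f'|r|^2$. Since $f(0)=0$, we also have $\int\Lambda|r'+fr|^2=\int\Lambda|r'|^2-\int\Lambda f'|r|^2$. Eliminating the term of indefinite sign,
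\[
(2-N)\int\Lambda|r'|^2+(N-1)\int\Lambda|r'+fr|^2=0 .
\]
Thus $r=0$. Now $g''+fg'=0$ and $g(0)=g'(0)=0$ force $g=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{opt}]
Use Crocco's variables $u=F_\eta\in[u_b,\lambda)$ and $\Theta(t,u)=F_{\eta\eta}$. Equation \eqref{Pr} becomes
\[
\Theta_{uu}+\frac u\Theta=\frac{u\Theta_t}{\Theta^2},\qquad \Theta_u(t,u_b)=0 .
\]
On compact subsets of $[u_b,\lambda)$, and uniformly in $t$, $\Theta$ is bounded in $C^3$ and bounded away from zero. Moreover $\Theta^2\lesssim\lambda-u$, because $(\Theta^2)_u=2F_{\eta\eta\eta}$ is bounded.

Let $\Theta^*(u)=\limsup_{t\to\infty}\Theta(t,u)$. This function is positive and locally Lipschitz, and $\Theta^*_u(u_b)=0$. For each $u_0$, some limit $\tilde\Theta$ of $t$-translates of $\Theta$ satisfies $\tilde\Theta\le\Theta^*$ with equality at $(0,u_0)$. At that point $\tilde\Theta_t=0$, so $\tilde\Theta_{uu}=-u_0/\Theta^*(u_0)$. Hence $-\Theta^*_{uu}\le u/\Theta^*$ in the viscosity sense, and therefore in distributions.

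For large $k$, the function $k\sqrt{\lambda-u}$ is a supersolution that lies above $\Theta^*$ and has negative slope at $u_b$. Apply the method of sub- and supersolutions on $[u_b,\lambda-1/j]$ and let $j\to\infty$. We obtain a solution $\Theta_0$ of $\Theta_0\Theta_0''=-u$, $\Theta_0'(u_b)=0$, lying between the two.

Put $\eta=\int_{u_b}^u du/\Theta_0$ and $f=-\Theta_0'$. Then $f_\eta=u$, $f_{\eta\eta}=\Theta_0$ and $f_{\eta\eta\eta}=-ff_{\eta\eta}$. Since $f_{\eta\eta}=\Theta_0(u_b)\exp(-\int_0^\eta f)$ cannot tend to zero at a finite $\eta$, we have $\eta\to\infty$ as $u\to\lambda$. So $f$ is the required profile.
\end{proof}

\section{Higher Order Layers}

We need the following solvability result. It is proved in Section \ref{sec.lin} from the estimate of Chapter II, which does not depend on the present section.

\begin{proposition}\label{solver}
Let $N=1+\sigma/2$. For each $k$ there is $k'$ such that the following holds when $M\ge k'$ and $\delta$ is small. If $|e^{(1+\sigma)t}R|_{k'}<\infty$, then there is $\Phi$ on $t\ge0$ with
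\[
\cL_F\Phi=R,\qquad \Phi=\Phi_\eta=0\text{ at }\eta=0,\qquad |e^{Nt}\Phi_\eta|_k\lesssim|e^{(1+\sigma)t}R|_{k'} .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{approx}]
Each step below loses a fixed number of derivatives and of powers of $\je$. This determines $M$. Put $\Phi_0=F-\lambda\eta$. We shall choose $\Phi_1,\dots,\Phi_n$ by Proposition \ref{solver}, and we write $d_j(t)=\Phi_j(t,\infty)$.

\emph{Euler terms.} By \eqref{H}, $d_0=d_\infty+O(\delta e^{-\sigma t})$ for a constant $d_\infty$. For $j\ge1$, $d_j=O(e^{-Nt})$. Derivatives obey the same bounds. Extend $\xi(d_0-d_\infty)$ and $\xi d_j$ to functions of $\xi\in\R$ that vanish for $\xi\le\frac12$. They are $O(\xi^\beta)$, with $\beta=1-\sigma$ and $\beta=-\sigma/2$ respectively.

Since $|\beta|<1$, their Poisson integrals, evaluated at $\xi(1+iz)$, are $O(\xi^\beta)$ for $\xi\ge\frac14$ and $0\le z\le2$ (compare \cite[Section 4]{Iy}). Rescaled Schauder estimates give the corresponding bounds on derivatives. Call these harmonic functions $\xi(E_0-d_\infty)$ and $\xi E_j$. Then $E_j(t,0)=d_j$, and for $z\le1$, together with derivatives in $(t,z)$,
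\[
E_0-d_\infty=O(\delta e^{-\sigma t}),\qquad E_j=O(e^{-Nt})\quad(j\ge1).
\]

\emph{The ansatz.} Fix $\chi\in C_c^\infty[0,\infty)$ equal to $1$ near $0$, and set
\[
\Psi^a=\lambda\eta+\sum_{j=0}^nh^j\Big[\Phi_j+E_j(t,z)-E_j(t,0)-\mu\,\p_zE_j(t,0)\,\eta\chi(\eta)\Big].
\]
The wall conditions hold exactly. This has the required form with
\[
G_j=\Phi_j-d_j-e^{-t}\p_zE_{j-1}(t,0)\,\eta\chi,
\]
where undefined terms are zero. The terms $\lambda\eta$ and $E_j(t,z)$ carry no vorticity. Hence every term of $\cN_\mu(\Psi^a)$ contains some $G_j$ or one of its derivatives, and inherits its decay in $\eta$.

\emph{The hierarchy.} Expand $\cN_\mu(\Psi^a)$ in $h$ at fixed $(t,\eta)$. The coefficient of $h^0$ is $\cN_0(F)=0$. For $1\le j\le n$ the coefficient of $h^j$ is $\cL_F\Phi_j+R_j$, where $R_j$ depends only on $\Phi_0,\dots,\Phi_{j-1}$.

The term $R_1$ is linear in $e^{-t}\p_zE_0(t,0)$, so it is $O(\delta e^{-(1+\sigma)t})$. The parameter $h$ enters only through $\mu=he^{-t}$ and through the brackets with $j\ge1$, and each of these decays at least like $e^{-t}$. Every term of $R_j$ with $j\ge2$, and every term of the Taylor remainder, contains two such factors. These terms are therefore $O(e^{-2t})$.

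We may thus solve $\cL_F\Phi_j=-R_j$ successively, and Taylor's formula gives \eqref{res}. We have $\Phi_1,E_1=O(\delta e^{-Nt})$, and both vanish if $F=f$. The bounds \eqref{GE}, \eqref{Xi1} and \eqref{Xi2} now follow from the ansatz, since $\mu\je\lesssim1$ on $\cD$.
\end{proof}

\part*{Chapter II: a-Priori Estimates for Remainder}
\addcontentsline{toc}{part}{Chapter II: a-Priori Estimates for Remainder}

\section{Overview of Results}

In this chapter $\mu=\mu(t)$ is any smooth positive function with
\begin{equation}\label{mu}
\mu\le3h,\qquad|\mu'|\le\mu,\qquad|\mu''|+|\mu'''|\lesssim\mu .
\end{equation}
If $\lambda=0$ we take $\ub=f'$. If $\lambda>0$, then $\ub(t,\eta)$ is any smooth function with $|\ub-f'|_{2m+8}\lesssim\delta$, the supremum now being over all $t$. Fix a smooth function $J(z)\ge1$ that equals $1+z^2$ for $z\le1$ and is constant for $z\ge2$. We write $J=J(\mu\eta)$, and note that $|J-1|\lesssim\mu\eta$. Let
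\[
A\phi=\mu\big(\tfrac14-\p_t^2\big)(\mu\phi),\qquad\Dm=\p_\eta^2-A,\qquad\gm\phi=(\phi_\eta,\mu\phi_t,\mu\phi).
\]
The operator $A$ is symmetric and does not involve $\eta$. It satisfies $\int\phi A\phi\,dt\simeq\int\mu^2(\phi_t^2+\phi^2)\,dt$.

The unknown is a real pair $\bu=(\phi,\theta)$ with
\begin{equation}\label{constr}
\Dm\phi=J\theta,\qquad\phi=\phi_\eta=0\ \text{ at }\eta=0 .
\end{equation}
For $1<N<2$ define
\begin{equation}\label{L}
\begin{aligned}
L\bu&=(-\Dm+\mu^2)\theta+\ub\theta_t-\ub_{\eta\eta}\phi_t+\ell\bu,\\
\ell\bu&=-f\theta_\eta-(N+1)f'\theta-f''\phi_\eta+(N-1)f'''\phi .
\end{aligned}
\end{equation}
Sources are triples $S=(S_0,S_1,S_2)$, and we write $\dv S=S_0+\p_\eta S_1+\p_t(\mu S_2)$.

\begin{definition}
Let $w^2=\je^{2m}+\iota\,\mu^2e^{\kappa\eta/2}$ and $w_1=\je^{3\iota/4}w$. We set
\begin{align*}
\|\bu\|_\cX&=\|w\theta\|+\|\hat\eta w\gm\theta\|+\|\je^{\iota/2}\gm\phi\|+\|\je\p_\eta\gm\phi\|,\\
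\|S\|_\cY&=\|\je w_1S_0\|+\|w_1S_1\|+\|w_1S_2\| .
\end{align*}
\end{definition}

We prove the estimate on the cylinder $(\R/2\pi T\mathbb Z)\times(0,H)$, with periodic $\mu$ and $\ub$, and with
\begin{equation}\label{top}
\phi=\theta=0\ \text{ at }\eta=H .
\end{equation}
Throughout, $T\ge1$, $H\ge1/h$, and $H$ is large in terms of $\min\mu$.

\begin{theorem}\label{apriori}
Let $h$ and $\delta$ be sufficiently small. Every smooth solution of \eqref{constr}, \eqref{top} and $L\bu=\dv S$ satisfies
\[
\|\bu\|_\cX\lesssim\|S\|_\cY,
\]
uniformly in $\mu$, $\ub$, $T$ and $H$.
\end{theorem}

\section{The Function Space $\cX$}

Hardy's inequality $\|\phi/\eta\|\lesssim\|\phi_\eta\|$ will be used without comment.

\begin{lemma}\label{ell}
Under \eqref{constr} and \eqref{top}, for every $\eta_1\ge1$,
\begin{align}
&\|\je\p_\eta\gm\phi\|+\|A\phi\|\lesssim\|w\theta\|+\|\gm\phi\|,\label{H2}\\
&\|\je^{1/4}\phi/w\|\lesssim\|\bu\|_\cX,\label{hardy}\\
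&\|\gm\phi\|^2\lesssim\|\bu\|_\cX\big(\|\phi\|_{L^2(\eta<\eta_1)}+\eta_1^{-1/4}\|\bu\|_\cX\big).\label{low}
\end{align}
\end{lemma}
\begin{proof}
If $\psi$ vanishes at $\eta=0$ and $\eta=H$, then $\|\Dm\psi\|^2=\|\psi_{\eta\eta}\|^2+2\|A^{1/2}\psi_\eta\|^2+\|A\psi\|^2$. Taking $\psi=(1+\eta)\phi$ gives \eqref{H2}. For $\lambda>0$, \eqref{hardy} follows from Hardy's inequality. For $\lambda=0$ it follows from $\phi^2\lesssim\log(2+\eta)\int\je\phi_\eta^2\,d\eta$. Finally,
\[
\|\gm\phi\|^2\simeq-\iint J\theta\phi\lesssim\|w\theta\|\|\phi/w\|,
\]
and \eqref{hardy} gives \eqref{low}.
\end{proof}

On the half-plane $\Pi=\R\times(0,\infty)$, let $\cX$ be the Banach space of pairs of finite norm that satisfy \eqref{constr}.

We shall also use the variable $s=\int dt/\mu$ and the notation $\tilde g=\mu^{1/2}g$. The map $g\mapsto\tilde g$ is an isometry from $L^2(dt)$ to $L^2(ds)$. A direct computation gives
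\begin{equation}\label{flat}
\tilde\phi_s=\mu^{1/2}\big(\mu\phi_t+\tfrac12\mu'\phi\big),\qquad
\tilde\phi_{ss}+\tilde\phi_{\eta\eta}=J\tilde\theta+q\mu^2\tilde\phi,\qquad q=\frac14-\frac{\mu''}{2\mu}+\frac{\mu'^2}{4\mu^2}.
\end{equation}

\begin{lemma}[Embeddings]\label{emb}
For $\bu=(\phi,\theta)$ and $\bu^*=(\phi^*,\theta^*)$ in $\cX$,
\[
\|\mu^{1/2}w_1\,\theta^*\,\gm\phi\|\lesssim\|\bu\|_\cX\|\bu^*\|_\cX,\qquad\|\nabla_{s,\eta}\tilde\phi\|_{L^\infty}\lesssim\|\bu\|_\cX .
\]
\end{lemma}
\begin{proof}
The vector $v=\gm\phi$ vanishes at $\eta=0$. One-dimensional Sobolev inequalities give
\begin{align*}
\sup_\eta\ \hat\eta^{-1}\je^{3\iota/2}|v|^2&\lesssim\int\big(\je^\iota|v|^2+\je^2|v_\eta|^2\big)\,d\eta,\\
\sup_t\ \mu\hat\eta w^2|\theta^*|^2&\lesssim\int\hat\eta w^2|\theta^*||\gm\theta^*|\,dt .
\end{align*}
Multiply these and integrate over $\Pi$ to obtain the first bound.

Now let $v=\nabla_{s,\eta}\tilde\phi$. By \eqref{flat} and Hardy's inequality, $\hat\eta\Delta_{s,\eta}v$ and $v/\hat\eta$ are $O(\|\bu\|_\cX)$ in $L^2(ds\,d\eta)$. On the disc $B$ of radius $\rho=\hat\eta/2$ about a given point, the interior estimate for the Laplacian bounds $|v|$ at the centre by $C(\rho\|\Delta v\|_{L^2(B)}+\rho^{-1}\|v\|_{L^2(B)})$. This is the second bound.
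\end{proof}

\section{Energy Estimates}

In this section $\bu$ is as in Theorem \ref{apriori}.

\subsection{Positivity Estimate}

\begin{lemma}\label{pos}
If $\lambda=0$, then $\|\phi_t\|_{L^2(\eta<1)}\lesssim\|\bu\|_\cX+\|S\|_\cY$.
\end{lemma}
\begin{proof}
Choose a smooth function $\nu(\eta)$ with $0\le\nu\le(f'''/f')^{1/2}$, which vanishes near $0$ and equals $(f'''/f')^{1/2}$ for $\eta\ge1$. Put
\[
\varpi=e^{-\int_0^\eta\nu},\qquad\beta=\varpi/f',\qquad p=\varpi\phi_t .
\]
By Lemma \ref{prof}, $\varpi\simeq e^{-\kappa\eta}$, $\beta\simeq1$, and the derivatives of $\beta$ decay exponentially. We multiply the equation by $-\beta p$.

Let $A'=[\p_t,A]$. By \eqref{constr},
\begin{equation}\label{thetat}
\theta_t+((J-1)\theta)_t=\Dm\phi_t-A'\phi .
\end{equation}
By \eqref{mu} and \eqref{H2}, $\|A'\phi\|\lesssim\|\bu\|_\cX$. One integration by parts in $t$ also gives $|\iint\varpi pA'\phi|\lesssim\|\gm\phi\|\|\gm p\|$.

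\emph{Convective terms.} Use \eqref{thetat}, and move the $t$-derivative off $(J-1)\theta=O(\mu\eta)\theta$. Then
\begin{align*}
-\iint(f'\theta_t-f'''\phi_t)\beta p&=\iint\Big(-\varpi p\,\Dm\phi_t+\frac{f'''}{f'}p^2\Big)+O(\|\bu\|_\cX\|\gm p\|)\\
&=\iint\Big(p_\eta^2+pAp+\Big(\frac{f'''}{f'}-\nu^2\Big)p^2\Big)+O(\|\bu\|_\cX\|\gm p\|).
\end{align*}
The last integral is $\gtrsim\|\gm p\|^2$.

\emph{Viscous term.} The function $\beta p$ vanishes to second order at $\eta=0$, and $\theta=p=0$ at $\eta=H$. Also $|[\Dm,\beta\varpi]\phi_t|\lesssim|p_\eta|+|p|$, and $\iint|\theta p|\le\|\eta\theta\|\|p/\eta\|$. Hence
\[
\iint\Dm\theta\,\beta p=\iint\theta\,\Dm(\beta\varpi\phi_t)=\iint\beta\varpi\theta\big((J\theta)_t+A'\phi\big)+O(\|\bu\|_\cX\|\gm p\|).
\]
The last integral is $O(\|\bu\|^2_\cX)$, because $\int\theta(J\theta)_t\,dt=\frac12\int J_t\theta^2\,dt$.

\emph{Remaining terms.} We have $\iint f\theta_\eta\beta p=-\iint\theta(f\beta p)_\eta$. This term, the term with $\mu^2\theta$, and the rest of $\ell\bu$ contribute $O(\|\bu\|_\cX\|\gm p\|)$. The source contributes $O(\|S\|_\cY\|\gm p\|)$.

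Altogether $\|\gm p\|\lesssim\|\bu\|_\cX+\|S\|_\cY$. Since $p=0$ at the wall, the lemma follows.
\end{proof}

\subsection{The Main Energy Estimate}

\begin{proposition}\label{garding}
For small $h$ and $\delta$, $\ \|\bu\|_\cX\lesssim\|S\|_\cY+\|\gm\phi\|$.
\end{proposition}
\begin{proof}
We write $\cE$ for any term that is $O\big((\|\bu\|_\cX+\|S\|_\cY)\|\gm\phi\|+(\delta+h)\|\bu\|_\cX^2\big)$.

\emph{Step 1: The multiplier.} Suppose $\lambda>0$. Fix a smooth $a_0(\eta)$, positive for $\eta>0$, equal to $\eta^2/(4|f'(0)|)$ near $0$ and to $\eta^{2m}$ for large $\eta$.
\begin{itemize}
\item In case (F), put $a=a_0$ and $c=-1$.
\item In case (R), require in addition that $a_0(\eta_c)f'''(\eta_c)=1$, which is possible by Lemma \ref{prof}. The function $\ub(t,\cdot)$ has a single simple zero $\eta_c(t)=\eta_c+O(\delta)$. Put $a=a_0(\eta)/(a_0\ub_{\eta\eta})(t,\eta_c(t))$ and $c=1$.
\end{itemize}
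In both cases let $b=(c-a\ub_{\eta\eta})/\ub$. The numerator vanishes wherever $\ub$ does, so $b$ is bounded in $C^2$. Moreover $b(t,0)=-1/|\ub(t,0)|$, and $a/a_0=1+O(\delta)$ in $C^2$.

Suppose $\lambda=0$. Choose smooth functions $b(\eta)<0$ and $a(\eta)$, with $a>0$ for $\eta>0$, such that
\[
[a,b]=[\eta^2/4,\,-1]\ \text{ near }0,\qquad[a,b]=[\eta^2f'/f''',\,-\eta^2]\ \text{ for }\eta\ge1 .
\]
Define $c(\eta)$ by \eqref{abc}. It vanishes for $\eta\ge1$.

In all cases \eqref{abc} holds and $a\simeq\hat\eta^2\je^{2m}$. We multiply the equation by $\cM=a\theta+b\phi$. The definitions and \eqref{hardy} give
\begin{equation}\label{pair}
\Big|\iint\cM\,\dv S\Big|\le\|S\|_\cY\Big(\Big\|\frac{\cM}{\je w_1}\Big\|+\Big\|\frac{|\cM_\eta|+\mu|\cM_t|}{w_1}\Big\|\Big)\lesssim\|S\|_\cY\|\bu\|_\cX .
\end{equation}

\emph{Step 2: Viscous terms.} There are no boundary terms, because $a$ and $\phi$ vanish to second order at the wall and \eqref{top} holds. We find
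\begin{align*}
\iint a\theta\,(-\Dm+\mu^2)\theta&=\iint a\big(\theta_\eta^2+(\mu\theta)_t^2+\tfrac54\mu^2\theta^2\big)-\tfrac12\iint a_{\eta\eta}\theta^2+\cE,\\
\iint b\phi\,(-\Dm+\mu^2)\theta&=\iint\theta\,(-\Dm+\mu^2)(b\phi)=-\iint bJ\theta^2+\cE .
\end{align*}
In the second line we used $|[\Dm,b]\phi|+\mu^2|b\phi|\lesssim w(|\gm\phi|+|\phi|/\je)$.

\emph{Step 3: The large terms.} By \eqref{abc},
\[
\iint(\ub\theta_t-\ub_{\eta\eta}\phi_t)\cM=-\iint c\,\theta\phi_t-\iint\Big(\tfrac12(a\ub)_t\theta^2+(b\ub)_t\theta\phi-\tfrac12(b\ub_{\eta\eta})_t\phi^2\Big).
\]
The last integral is $\cE$. In the first, write $\theta=\phi_{\eta\eta}-A\phi-(J-1)\theta$. The part with $J-1=O(\mu\eta)$ is $\cE$. So is the part with $A$: setting $v=\mu\phi$,
\[
\int A\phi\,\phi_t\,dt=\int\big(\tfrac14v-v_{tt}\big)\Big(v_t-\frac{\mu'}{\mu}v\Big)dt=O\Big(\int(v_t^2+v^2)\,dt\Big).
\]
What remains is $-\iint c\,\phi_{\eta\eta}\phi_t=\iint c'\phi_\eta\phi_t$. This vanishes if $\lambda>0$, and it is $\cE$ by Lemma \ref{pos} if $\lambda=0$.

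\emph{Step 4: The terms $\ell\bu$.} Integrating by parts in $\eta$,
\[
\iint\cM\,\ell\bu=\iint\big(\tfrac12(fa)_\eta-(N+1)f'a\big)\theta^2+I+\cE,\qquad I=\iint\theta\,(fb\phi)_\eta .
\]
If $\lambda>0$, then $I=\cE$. If $\lambda=0$, then $fb+\kappa\eta^2$ decays exponentially, and $|J-1|\eta^2\lesssim\mu\eta^3\lesssim w$. Hence
\[
I=-\kappa\iint\Dm\phi\,(\eta^2\phi)_\eta+\cE=\kappa\iint\eta\big(3\phi_\eta^2+\phi A\phi\big)-\frac\kappa2H^2\int\phi_\eta^2(t,H)\,dt+\cE .
\]
We have $A\ge\frac14\mu_0^2$, where $\mu_0=\min\mu$. Solving the Dirichlet problem $\Dm\phi=J\theta$ by the spectral theorem gives
\[
\|\phi_\eta(\cdot,H)\|_{L^2_t}\le\int_0^He^{-\mu_0(H-\eta)/2}\|J\theta(\cdot,\eta)\|_{L^2_t}\,d\eta .
\]
Since $w\ge\mu_0e^{\kappa\eta/4}$, the right side is $\|\bu\|_\cX$ times a factor that decays exponentially in $H$. So the boundary term is $\cE$ when $H$ is large in terms of $\mu_0$.

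\emph{Step 5: Summation.} Steps 2--4 give
\[
\iint\big(a|\gm\theta|^2+\iota\,\eta|\gm\phi|^2\big)+C\iint\Gamma\theta^2\le C\iint\cM\,\dv S+\cE
\]
for some constant $C>0$, where
\[
\Gamma=-bJ-\tfrac12a_{\eta\eta}+\tfrac12(fa)_\eta-(N+1)f'a .
\]
By the choice of $a$ and $b$, $\Gamma\gtrsim1$ near the wall. For large $\eta$ we have $\Gamma\gtrsim\eta^{2m}$. Indeed $\Gamma=\lambda a\,(m-N-\frac12+o(1))$ if $\lambda>0$, and $\Gamma\ge\eta^2-O(\eta)$ if $\lambda=0$. In between, $\Gamma$ is bounded, and for fixed $\zeta\in C_c^\infty(0,\infty)$ one integration by parts gives
\[
\iint\zeta^2\theta^2\le\iint\zeta^2\theta\,\Dm\phi=\cE .
\]
Together with \eqref{pair}, this yields
\begin{equation}\label{almost}
\|\je^m\theta\|^2+\|\hat\eta\je^m\gm\theta\|^2+\|\je^{\iota/2}\gm\phi\|^2\lesssim\|S\|_\cY\|\bu\|_\cX+|\cE| .
\end{equation}

\emph{Step 6: The exponential weight when $\lambda=0$.} Let $a_1(\eta)\ge0$ be smooth, zero for $\eta\le1$ and equal to $e^{\kappa\eta/2}$ for $\eta\ge2$. Multiply the equation by $\mu^2a_1\theta$, for which \eqref{pair} also holds. The terms $(-\Dm+\mu^2)\theta-f\theta_\eta$ give
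\[
\iint a_1\Big[\mu^2\theta_\eta^2+(\mu^2\theta)_t^2+\Big(\frac54-\frac{\mu'^2}{\mu^2}\Big)\mu^4\theta^2\Big]+\frac12\iint\big((fa_1)'-a_1''\big)\mu^2\theta^2 .
\]
Here $(fa_1)'-a_1''=(\frac14\kappa^2+o(1))a_1$ as $\eta\to\infty$. All other terms have a factor $a_1f^{(j)}=O(e^{-\kappa\eta/2})$ with $j\ge1$, and they are $O(h)\|\bu\|_\cX^2$. Hence $\je^m$ may be replaced by $w$ in \eqref{almost}.

By \eqref{H2} we conclude that $\|\bu\|_\cX^2\lesssim\|S\|_\cY\|\bu\|_\cX+|\cE|$. The proposition follows by Young's inequality.
\end{proof}

\section{Removal of the Lower Order Term}

We use a parametric form of Ehrling's lemma.

\begin{lemma}\label{ehr}
Let $\mathcal I$ be a compact linear map from a Hilbert space $\mathcal H$ to another Hilbert space. Let $l_j(\omega)$, $j\ge1$, be bounded linear functionals on $\mathcal H$, norm-continuous in $\omega\in[-\omega_0,\omega_0]$. Suppose that for each $\omega$ their only common zero is $0$. Then for every $\nu>0$ there are $j_0$ and $C$ such that
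\[
\|\mathcal Iv\|^2\le\nu\|v\|^2+C\sum_{j\le j_0}|l_j(\omega)v|^2\qquad\text{for all }v\in\mathcal H,\ |\omega|\le\omega_0 .
\]
\end{lemma}
\begin{proof}
Otherwise there are unit vectors $v_k$ and numbers $\omega_k$ with $\|\mathcal Iv_k\|^2>\nu+k\sum_{j\le k}|l_j(\omega_k)v_k|^2$. Along a subsequence, $v_k\rightharpoonup v$ and $\omega_k\to\omega$. Then $\mathcal Iv\ne0$, while $l_j(\omega)v=0$ for all $j$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{apriori}]
Suppose the theorem fails. Then there is a sequence of coefficients, cylinders and solutions with $h,\delta\to0$, $\|\bu\|_\cX=1$ and $\|S\|_\cY\to0$. We omit the index. By Proposition \ref{garding} and \eqref{low}, a contradiction follows once we show that
\begin{equation}\label{goal}
\|\phi\|_{L^2(\eta<\eta_1)}\to0\qquad\text{for every fixed }\eta_1 .
\end{equation}

Fix $\zeta\in C_c^\infty(0,\infty)$ and write $\langle g,\zeta\rangle=\int g\zeta\,d\eta$. Let $o(1)$ denote functions of $t$ that tend to zero in $L^2$. For $g=\langle\phi,\zeta\rangle$ or $g=\langle\theta,\zeta\rangle$, the function $v=\mu g$ is bounded in $H^1_t$. Hence
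\[
Ag=-\p_t(\mu v_t)+\mu'v_t+\tfrac14\mu v=\p_to(1)+o(1).
\]
The terms containing $\ub-f'$, $J-1$, $\mu^2\theta$ or $S$ have the same form. Therefore
\begin{align}
\langle\theta-\phi_{\eta\eta},\zeta\rangle&=\p_to(1)+o(1),\label{t1}\\
\p_t\langle f'\theta-f'''\phi,\zeta\rangle+\langle\ell\bu-\theta_{\eta\eta},\zeta\rangle&=\p_to(1)+o(1).\label{t2}
\end{align}
Below, $\zeta_j$ runs through a sequence of test functions that separates distributions.

\emph{Step 1: Bounded frequencies.} Let $P$ be the projection onto $t$-frequencies $|\tau|\le\tau_0$, with $\tau_0$ fixed. Let $\mathcal H$ be the space of complex pairs $(g,\vartheta)$ with $g(0)=g'(0)=0$ and with squared norm
\[
\|g'\|_{L^2}^2+\|g''\|^2_{L^2(0,1)}+\|\je^m\vartheta\|_{L^2}^2+\|\hat\eta\je^m\vartheta'\|_{L^2}^2 .
\]
Let $\mathcal I(g,\vartheta)=g\in L^2(0,\eta_1)$. By Lemma \ref{gap}, the functionals
\[
\langle\vartheta-g'',\zeta_j\rangle,\qquad\langle i\tau(f'\vartheta-f'''g)+\ell(g,\vartheta)-\vartheta'',\zeta_j\rangle
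\]
have no common zero other than $0$.

Extend $\bu$ by zero to $\eta>H$. Apply Lemma \ref{ehr} to its Fourier coefficients with $|\tau|\le\tau_0$, and sum. By \eqref{t1} - \eqref{t2}, $\limsup\|P\phi\|^2_{L^2(\eta<\eta_1)}\lesssim\nu$ for every $\nu>0$. So $P\phi\to0$ in $L^2(\eta<\eta_1)$ for all $\tau_0$ and $\eta_1$. By \eqref{t1}, also $P\langle\theta,\zeta\rangle\to0$ for every $\zeta$.

\emph{Step 2: Rayleigh's equation.} By \eqref{t2}, $\langle f'\theta-f'''\phi,\zeta\rangle$ is the sum of an $o(1)$ term and a term bounded in $H^1_t$. Its part with $|\tau|>\tau_0$ is therefore $O(1/\tau_0)+o(1)$ in $L^2$. Its part with $|\tau|\le\tau_0$ tends to zero by Step 1. Thus it tends to zero in $L^2$. By \eqref{flat}, this means that
\begin{equation}\label{ray}
\big\langle f'(\tilde\phi_{ss}+\tilde\phi_{\eta\eta})-f'''\tilde\phi,\zeta\big\rangle\to0\quad\text{in }L^2(ds).
\end{equation}

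Now take $\mathcal H=\{g\in H^2(0,\eta_1):g(0)=g'(0)=0\}$. We claim that, for real $k$, the equation $f'(g''-k^2g)=f'''g$ has only the zero solution in $\mathcal H$. By uniqueness for ODEs, $g=0$ up to the first zero of $f'$. This settles cases (F) and (S). In case (R), $g\in C^1$ gives $g(\eta_c)=g'(\eta_c)=0$. For $\eta>\eta_c$ we then have
\[
|g''(\eta)|\lesssim\frac{|g(\eta)|}{\eta-\eta_c}\le\sup_{[\eta_c,\eta]}|g'|,
\]
and Gronwall's inequality proves the claim.

Expand $\tilde\phi$ in a Fourier series in $s$, and note that it is bounded in $L^2_s\mathcal H$. By Lemma \ref{ehr} and \eqref{ray}, the part with frequencies $|k|\le k_0$ tends to zero in $L^2(\eta<\eta_1)$. The rest is $O(1/k_0)$, because $\tilde\phi_s$ is bounded in $L^2$. As $k_0$ is arbitrary, \eqref{goal} follows.
\end{proof}

\part*{Chapter III: Existence}
\addcontentsline{toc}{part}{Chapter III: Existence}

\section{Step 1: The Linear Problems}\label{sec.lin}

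Extend $F_\eta-f'$ smoothly to $t\in\R$ so that it vanishes for $t\le-1$ and is $O(\delta)$ in $|\cdot|_M$. From now on $\ub=F_\eta$.

\begin{lemma}\label{inv}
Let $\mu$ satisfy \eqref{mu} on $\R$, and let $h$ and $\delta$ be small. There is a linear map $\mathcal S:\cY\to\cX$ on $\Pi$, of norm $O(1)$, such that $L\mathcal SS=\dv S$.
\end{lemma}
\begin{proof}
In $\mu$ and $\ub$, replace $t$ by $T\sin(t/T)$. The new coefficients are periodic, obey the same bounds, and converge locally to the old ones as $T\to\infty$.

On the cylinder, \eqref{constr}, \eqref{top} and $L\bu=\dv S$ form a fourth order elliptic boundary value problem for $\phi$. Its principal part $-\Dm J^{-1}\Dm$ is invertible by the Lax-Milgram lemma, with $\theta|_{\eta=H}=0$ as the natural boundary condition. So the problem has index zero. By Theorem \ref{apriori} it has a unique smooth solution for each $S\in C_c^\infty(\Pi)^3$, once $T$ and $H$ are large.

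Let $T,H\to\infty$, and take weak limits along one subsequence for a countable dense set of sources. The uniform estimate allows us to extend the resulting linear map to $\cY$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{solver}]
For $\theta=\phi_{\eta\eta}$ we have $e^{Nt}\cL_F(e^{-Nt}\phi)=(L|_{\mu=0}+K_0)\bu$, where
\[
K_0\bu=-(F+F_t-f)\theta_\eta-(N+1)(F_\eta-f')\theta+(F_{\eta\eta t}-F_{\eta\eta}+f'')\phi_\eta+(N-1)(F_{\eta\eta\eta}-f''')\phi .
\]
Extend $R$ to $t\in\R$ so that it vanishes for $t\le-1$. By approximation we may assume that it is smooth with bounded support.

Take $\mu$ to be a small \emph{constant}. Then $\p_t$ commutes with \eqref{constr} and \eqref{top}. Periodize the coefficients as in Lemma \ref{inv}, and fix $k_1$. The expression $K_0\bu$ is of the form $\dv S$ with $\|S\|_\cY\lesssim\delta\|\bu\|_\cX$. For $j\le k_1$, the commutator $[\p_t^j,L+K_0]\bu$ is of this form with $\|S\|_\cY\lesssim\delta\sum_{i\le j}\|\p_t^i\bu\|_\cX$. Both vanish when $\lambda=0$. By Theorem \ref{apriori}, the equation $(L+K_0)\bu=e^{Nt}R$ is therefore solvable on the cylinders for small $\delta$, with
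\[
\sum_{j\le k_1}\|\p_t^j\bu\|_\cX\lesssim\sum_{j\le k_1}\|\je w_1\p_t^j(e^{Nt}R)\|\lesssim|e^{(1+\sigma)t}R|_{k'} .
\]

Let $T,H\to\infty$ and then $\mu\to0$. In the limit $\theta=\phi_{\eta\eta}$, and $\Phi=e^{-Nt}\phi$ solves $\cL_F\Phi=R$ with zero Cauchy data at the wall. The functions $\phi_\eta$, $\je^m\theta$ and $\hat\eta\je^m\theta_\eta$ are bounded in $H^{k_1}_tL^2_\eta$. The equation can be written as
\begin{multline}\label{ode}
\p_\eta\big(\theta_\eta+(F+F_t)\theta\big)=F_\eta(\theta_t-N\theta)+F_{\eta t}\theta+(F_{\eta\eta t}-F_{\eta\eta})\phi_\eta\\-F_{\eta\eta\eta}\big(\phi_t-(N-1)\phi\big)-e^{Nt}R .
\end{multline}
This bounds $\theta_\eta$ up to the wall, and then each further $\eta$-derivative, at the cost of finitely many $t$-derivatives and powers of $\je$.

If $\lambda>0$, both $m$ and $k_1$ may be taken as large as we like. Sobolev embedding and $\phi_\eta=-\int_\eta^\infty\theta$ then give the claim. If $\lambda=0$, every term on the right of \eqref{ode} other than the last has a coefficient $O(e^{-\kappa\eta})$. Integrate \eqref{ode} from $\eta=\infty$, and then from $\eta=1$ with the integrating factor $\Lambda\simeq e^{\kappa\eta}$. This gives the decay $\je^{-k}e^{-\kappa\eta/2}$, and we conclude in the same way.
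\end{proof}

\section{Step 2: Nonlinear Existence}

\begin{proof}[Proof of Theorem \ref{main}]
Take $N=\frac32$, and $m=3$ if $\lambda>0$. Extend $\mu=he^{-t}$ to $t<0$ so that \eqref{mu} holds. On $\cD$ we look for
\[
\Psi=\Psi^a+e^{-3t/2}\phi,\qquad W=W^a+e^{-3t/2}\theta .
\]
For $t>0$ we have $A=-\mu^2(\p_t-\frac12)(\p_t-\frac32)$. Hence the relation between $W$ and $\Psi$ in \eqref{vel}, together with the wall conditions, is exactly \eqref{constr}. Equation \eqref{Nmu} becomes
\begin{equation}\label{fix}
L\bu+K\bu+Q(\bu,\bu)+e^{3t/2}\cN_\mu(\Psi^a)=0\qquad\text{on }\cD,
\end{equation}
where
\begin{align*}
K\bu&=\mu^2(4\theta_t-9\theta)+\Xi_\eta\theta_t-(\Psi^a+\Psi^a_t-f)\theta_\eta-\tfrac52(\Psi^a_\eta-f')\theta\\
&\qquad+(W^a_t-W^a+f'')\phi_\eta-\Upsilon_\eta\phi_t+\tfrac12(W^a_\eta-f''')\phi,\\
Q(\bu,\bu^*)&=\p_t\big(e^{-3t/2}\phi_\eta\theta^*\big)-\p_\eta\big(e^{-3t/2}(\phi_t-\tfrac12\phi)\theta^*\big)-\tfrac32e^{-3t/2}\phi_\eta\theta^* .
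\end{align*}
We write each of the last three terms of \eqref{fix} as $\dv S$ on $\cD$, and extend $S$ by zero to $\Pi$. Call the resulting triples $S^K\bu$, $S^Q(\bu,\bu^*)$ and $S^a$.

By \eqref{res}, $\|S^a\|_\cY\lesssim h^{n+1}$.

For $K$ we take $S_2=(4\mu+\Xi_\eta/\mu)\theta$ and $S_1=-(\Psi^a+\Psi_t^a-f)\theta$. Then $S_0$ contains no derivative of $\theta$. On $\cD$ we have $\mu\je\lesssim1$, and so $\mu\je^{3/4}\lesssim h^{1/4}$. By \eqref{H} and \eqref{Xi1}, and by \eqref{Xi2} when $\lambda=0$,
\[
\|S^K\bu\|_\cY\lesssim(\delta+h^{1/4})\|\bu\|_\cX .
\]

For $Q$ we use $e^{-3t/2}=(\mu/h)^{3/2}$. This gives $\je|S_0|+|S_1|+|S_2|\lesssim h^{-3/2}\mu^{1/2}|\gm\phi||\theta^*|$. By Lemma \ref{emb},
\[
\|S^Q(\bu,\bu^*)\|_\cY\lesssim h^{-3/2}\|\bu\|_\cX\|\bu^*\|_\cX .
\]

Since $n+1>\frac32$, the map
\[
\bu\mapsto-\mathcal S\big(S^K\bu+S^Q(\bu,\bu)+S^a\big)
\]
is a contraction on a ball of radius $Ch^{n+1}$ in $\cX$, for small $h$ and $\delta$. Its fixed point solves \eqref{fix}. By \eqref{vel}, \eqref{flat} and Lemma \ref{emb},
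\[
|\nabla\Psi^{\rm rem}|=\frac{e^{-3t/2}\mu^{-1/2}|\nabla_{s,\eta}\tilde\phi|}{|1+iz|}\lesssim h^{n+\frac12}\xi^{-1}.
\]
This is \eqref{rem}. The limit in \eqref{BC} follows from \eqref{vel}, \eqref{GE} and \eqref{rem}.

The velocity is bounded, is locally $H^1$ up to the wall, and solves the vorticity equation in the simply connected domain $\Omega$. It is therefore a weak solution of \eqref{NS} for some pressure. It is smooth up to the wall by the regularity theory for the Stokes system.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We use \eqref{vel}, \eqref{GE}, and $\mu\le\sqrt{\eps/X}$. For $n\ge2$ the remainder contributes $O(\eps(X+Y)^{-1/2})$. The terms with $j\ge1$ contribute $O(\mu)$ to $U^{NS}$ and $O(\mu^2)$ to $V^{NS}$. The term $E_0$ contributes $O(\mu)$ to $U^{NS}$ and exactly $\sqrt\eps\,v^1_e$ to $V^{NS}$.

The term $G_0$ contributes $[G_{0\eta},\,-\mu(G_0+G_{0t}-\eta G_{0\eta})]+O(\mu^2)$. The pair $[u^0_p,\sqrt\eps\,v^0_p]$ is given by the same expression with $(t,\eta,\mu)$ replaced by
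\[
\Big(t+\tfrac12\log(1-z^2),\ \frac{\eta}{\sqrt{1-z^2}},\ \frac{\mu}{\sqrt{1-z^2}}\Big).
\]
For $z\le\frac12$ the two differ by $O(\mu^2)$, by the mean value theorem. For $z>\frac12$ both are $O(\mu^2)$, by the decay of $G_0$. This proves \eqref{corU} and \eqref{corV}.

If $F=f$, then $\lambda\eta+G_0+E_0=f$, and the other terms of the expansion are $O(h^2e^{-t})$. This gives \eqref{corS}.
\end{proof}

\end{document}
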